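\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\HC}{\mathrm{H}}
\newcommand{\gd}{\operatorname{gdeg}}
\newcommand{\sm}{\mathrm{sm}}

\begin{document}
\title{Small degrees of Gauss maps of theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gauss map of an irreducible theta divisor in dimension $g$ is a generically finite map to $\PP^{g-1}$. Codogni, Grushevsky and Sernesi asked which degrees it can have. We determine the least degree on simple abelian varieties: it is $2^{g-1}$, the value for hyperelliptic Jacobians. The lower bound known before was linear in $g$. The whole of the new bound is contributed by a single point of order two.

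Without simplicity the bound can fail. We compute the degree exactly on a family of abelian varieties isogenous to products of elliptic curves. The answer is a subset-sum count. It yields an indecomposable sixfold of degree $28$, and shows that $2^{g-o(g)}$ consecutive even integers occur as degrees in dimension $g$.
\end{abstract}
\maketitle

\section{Introduction}

Let $A$ be a complex abelian variety of dimension $g\ge 2$, let $V=\HC^0(A,\Omega^1_A)$, and let $X\subset A$ be a subvariety. A general form $\omega\in V$ has finitely many zeros on the smooth locus $X^{\sm}$. Their number is the \emph{Gauss degree} $\gd X$. For smooth $X$ it equals $(-1)^{\dim X}\chi(X)$. For a divisor it is the degree of the Gauss map $X\dashrightarrow \PP V$, which sends a smooth point to its conormal line.

Suppose $\Theta$ is the theta divisor of a principal polarization on $A$. Then $\gd\Theta=g!$ if $\Theta$ is smooth, and $\gd \Theta=0$ exactly when $(A,\Theta)$ is decomposable. The values in between stratify the moduli space $\mathcal{A}_g$. Codogni, Grushevsky and Sernesi found them for $g\le 4$, and posed for $g \ge 5$ the following \cite[Question 1.7]{CGS}.

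\vspace{2mm}\noindent{\bf Degree problem:} Which integers are Gauss degrees of theta divisors on $g$-dimensional principally polarized abelian varieties?
\vspace{2mm}

The known values come from a detailed description of $\Theta$ or of its singularities. Andreotti, in proving Torelli's theorem, found that the degree is $2^{g-1}$ for hyperelliptic Jacobians and $\binom{2g-2}{g-1}$ for all other Jacobians \cite{An}. Verra treated general Prym varieties \cite{Ve}, and Podelski treated theta divisors with transversal $A_1$ singularities \cite{Po}. Codogni and Kr\"amer proved that the degree is lower semicontinuous, and that both Jacobian loci are components of the resulting closed strata \cite{CK}. In these computations singularities lower the degree, so a lower bound obtained this way needs control of all the singularities of $\Theta$.

Lower bounds have come instead from the traces of holomorphic forms. For irreducible $\Theta$ the degree is even, and it is at least $4$ once $g\geq 3$ \cite[Lemma 3.1]{CGS}. The bound of Alzati and Pirola on degrees of irrationality \cite{AP} gives $\gd\Theta\ge g$. For \emph{smooth} subvarieties of dimension $d$ with ample normal bundle, there are also bounds exponential in $\min(d,\sqrt g)$ \cite{JKLM}.

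This leaves a gap between a linear bound and exponential examples. We close it for simple abelian varieties, with no hypothesis on the singularities.

\begin{thm}\label{thm:simple}
Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $g\ge2$. If $A$ is simple, then
\[\gd\Theta\ge 2^{g-1}.\]
For every $g$, equality holds for some simple hyperelliptic Jacobian.
\end{thm}

The proof is local. Choose $\Theta$ symmetric, let $x$ be a smooth point of $\Theta$ of order at most two, and let $\omega$ be conormal to $\Theta$ at $x$. The function $\int_x\omega$ on $\Theta$ is odd and has no linear term, so it vanishes to order three. If its critical point is isolated, it therefore has multiplicity at least $2^{g-1}$, and splits into that many zeros when $\omega$ is perturbed. If it is not isolated, then $A$ is not simple. The same argument works in any codimension.

\begin{thm}\label{thm:subvariety}
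Let $A$ be simple, and let $X\subsetneq A$ be an irreducible subvariety of dimension $d\ge 1$. If $X=2x-X$ for some $x\in X^{\sm}$, then $\gd X\ge 2^d$.
\end{thm}

For theta divisors we may choose among many points $x$, and this lets us weaken the hypothesis. Write $V_0\subset V$ for the set of forms which vanish on some nonzero abelian subvariety of $A$.

\begin{thm}\label{thm:quadric}
Let $(A,\Theta)$ be indecomposable. If some nonzero quadratic form on $V$ vanishes on $V_0$, then $\gd\Theta\ge 2^{g-1}$. This applies in each of the following cases:
\begin{enumerate}
\item $A$ is simple;
\item $A$ is isogenous to a product of two non-isogenous simple abelian varieties;
\item $A$ is isogenous to $B\times B$, where $\dim B\ge2$ and $\operatorname{End}B=\Z$.
\end{enumerate}
\end{thm}

\vspace{2mm}
Some hypothesis is needed, since Varley's fourfold \cite{Va} has Gauss degree $4$ \cite[Proposition 4.2]{CGS}. To see what happens when there are many abelian subvarieties, we place this example in a family that exists in every dimension. For $w=(w_1,\ldots,w_g)$ with all $w_j\in\C\setminus\{0,\pm1\}$, put
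\[
M_g=g\binom{g-1}{\lfloor g/2\rfloor},\qquad
N(w)=\#\Big\{\epsilon\in\{\pm1\}^g\,:\,\prod_j w_j^{\epsilon_j}=1\Big\}.
\]

\begin{thm}\label{thm:family}
For $g\ge3$ and every such $w$, there is an indecomposable principally polarized abelian variety $(A_w,\Theta_w)$, isogenous to a product of $g$ elliptic curves, with
\[\gd\Theta_w=M_g-N(w).\]
\end{thm}

\begin{corollary}\label{cor:values}
\leavevmode
\begin{enumerate}
\item There is an indecomposable principally polarized abelian sixfold of Gauss degree $28<2^5$.
\item Let $g\ge5$, $b=\lfloor\sqrt{g-1}\rfloor-1$ and $c=\binom{b}{\lfloor b/2\rfloor}$. Every integer $M_g-2k$ with $0\le k<c^b$ is the Gauss degree of an irreducible theta divisor in dimension $g$. In particular, at least $2^{g-O(\sqrt g\log g)}$ consecutive even integers occur.
\end{enumerate}
\end{corollary}

So the Gauss stratification of $\mathcal{A}_g$ has exponentially many nonempty strata, although $\dim\mathcal{A}_g$ is quadratic in $g$.

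These results settle the lower end of the degree problem for simple abelian varieties, but not the whole problem. We do not determine the least degree over all indecomposable $(A,\Theta)$. Nor do we know whether equality in Theorem \ref{thm:simple} forces $(A,\Theta)$ to be a hyperelliptic Jacobian.

Section \ref{sec:geom} studies zeros of one-forms on subvarieties and contains the local estimate. In Section \ref{sec:ell} we construct $(A_w,\Theta_w)$ and count zeros along a polar curve. The statements above are deduced in Section \ref{sec:deg}. Appendix \ref{sec:theta} recalls what we need about gradients of odd theta functions.

\section{Geometry of one-forms on subvarieties}\label{sec:geom}

\subsection{The Gauss degree}
This subsection is standard; compare \cite{CK}. Let $X\subset A$ be closed, reduced and of pure dimension $d$, with $0<d<g$. For $\omega\in V$, write $Z_X(\omega)\subset X^{\sm}$ for the zero scheme of the one-form $\omega|_{X^{\sm}}$.

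\begin{lemma}\label{lem:general}
Let $Y\subset X$ be closed and nowhere dense. For general $\omega$, the scheme $Z_X(\omega)$ is finite, reduced and disjoint from $Y$, and its cardinality does not depend on $\omega$.
\end{lemma}
\begin{proof}
The conormal bundle $\Lambda$ is the kernel of the surjection $X^{\sm}\times V\to T^*X^{\sm}$. It is smooth of pure dimension $g$, and the scheme-theoretic fibre of $\Lambda\to V$ over $\omega$ is $Z_X(\omega)$. Since $\dim V=g$ and we are in characteristic zero, this map is finite \'etale over a dense open subset of $V$, possibly with empty fibres. The part of $\Lambda$ over $Y$ has dimension less than $g$, so it does not dominate $V$.
\end{proof}

This cardinality is $\gd X$. For an isogeny $\pi:A'\to A$, the definition gives at once
\begin{equation}\label{eq:isogeny}
\gd\pi^{-1}(X)=\deg\pi\cdot\gd X.
\end{equation}

If $x$ is an isolated point of $Z_X(\omega)$, we write $\mu_x(\omega)$ for the length of $Z_X(\omega)$ at $x$.

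\begin{lemma}\label{lem:conservation}
For any $\omega\in V$, the sum of $\mu_x(\omega)$ over the isolated points $x$ of $Z_X(\omega)$ is at most $\gd X$.
\end{lemma}
\begin{proof}
Choose disjoint closed coordinate balls $U_x\subset X^{\sm}$ about these points, each containing no other zero of $\omega$. On $U_x$ the form is a holomorphic map to $\C^d$ with a single zero, of local degree $\mu_x(\omega)$. Hence every $\omega'$ close enough to $\omega$ has exactly $\mu_x(\omega)$ zeros in $U_x$, counted with multiplicity. Take $\omega'$ general as in Lemma \ref{lem:general}. Then these zeros are simple, and they are among the $\gd X$ points of $Z_X(\omega')$.
\end{proof}

The next observation is well known; see \cite[Lemma 11.1]{CvdG}.

\begin{lemma}\label{lem:finite}
If $\omega\notin V_0$, then $Z_X(\omega)$ is finite.
\end{lemma}
\begin{proof}
Suppose $Z_X(\omega)$ contains an irreducible curve. Let $C$ be the normalization of its closure, with its nonconstant map $\nu:C\to A$. On a dense open subset $\nu$ factors through $X^{\sm}$ and lands in the zeros of $\omega|_{X^{\sm}}$, so $\nu^*\omega=0$. Up to translation, $\nu$ factors through a homomorphism $J(C)\to A$, whose image $B$ is a nonzero abelian subvariety. Restriction $\HC^0(J(C),\Omega^1)\to \HC^0(C,\Omega^1)$ is an isomorphism, so $\omega$ pulls back to zero on $J(C)$. As $J(C)\to B$ is surjective, $\omega|_B=0$.
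\end{proof}

\subsection{Centres of symmetry}

\begin{definition}
A \emph{smooth centre} of $X$ is a point $x\in X^{\sm}$ with $2x-X=X$.
\end{definition}

It is classical that the Gauss map of a theta divisor is even about such a point, and its symmetric singularities were studied by Adams, McCrory, Shifrin and Varley \cite{AMSV}. We need only the following estimate.

\begin{lemma}\label{lem:local}
Let $x$ be a smooth centre of $X$ which is an isolated point of $Z_X(\omega)$. Then $\mu_x(\omega)\ge 2^d$.
\end{lemma}
\begin{proof}
Translate $x$ to the origin and pass to the universal cover $T_0A$, on which $\omega$ is a linear form. Put $T=T_xX$ and choose a linear complement $T'$. Near the origin, $X$ is the graph of a holomorphic germ $h:T\to T'$ with $h(0)=0$ and $dh(0)=0$. The graph is invariant under $z\mapsto -z$, so $h$ is odd. Thus $h$ has no terms of degree less than three.

Since $\omega$ vanishes on $T$, we have $\omega|_X=df$ for $f=\omega\circ h$. Let $\mm$ be the maximal ideal of the regular local ring $\oO=\oO_{T,0}$. Then $f\in\mm^3$, so the ideal $I$ of the $d$ partial derivatives of $f$ lies in $\mm^2$. By hypothesis $I$ is $\mm$-primary, so these derivatives form a regular sequence, and the colength of $I$ is its Samuel multiplicity. Therefore
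\[\mu_x(\omega)=\dim_\C\oO/I=e(I)\ge e(\mm^2)=2^d.\qedhere\]
\end{proof}

Lemmas \ref{lem:conservation}, \ref{lem:finite} and \ref{lem:local} together give:

\begin{proposition}\label{prop:main}
Let $\omega\in V\setminus V_0$, and suppose that $\omega$ vanishes on $T_xX$ for $n$ distinct smooth centres $x$. Then $\gd X\ge 2^d n$.
\end{proposition}

\section{Theta divisors from products of elliptic curves}\label{sec:ell}

\subsection{The construction}
We glue polarizations of degree two along their kernels. For two factors this is a construction of Debarre \cite{De}, whose Gauss degrees are computed in \cite{Po}.

For $w\in\C\setminus\{0,\pm1\}$, let $E_w$ be the smooth projective curve of genus one
\[y^2=(u^2-w)(u^2-w^{-1}),\]
with any choice of origin, and let $\eta=du/y$. The commuting involutions
\[\alpha(u,y)=(-u,-y),\qquad \beta(u,y)=(1/u,-y/u^2)\]
preserve $\eta$, so they are the translations by two distinct points of order two. Put
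\[\psi=\frac{d\log u}{\eta}=\frac yu .\]
This function has degree four. It has simple poles at the four points where $u\in\{0,\infty\}$. It has simple zeros at the four ramification points of $u$, where $u=\pm s^{\pm1}$ with $s^2=w$.

Now let $w=(w_1,\ldots,w_g)$ and $P=\prod_j E_{w_j}$. We use the subscript $j$ for objects coming from the $j$th factor. Let $F=u_1\cdots u_g$, with divisor of zeros $D_0$ and divisor of poles $D_\infty$, and let $D$ be the divisor of zeros of $F-1$. Let $K$ be the group of translations generated by the $\alpha_j\alpha_k$ and by $\beta_1\cdots\beta_g$. It has order $2^g$. We set $A_w=P/K$.

\begin{lemma}\label{lem:principal}
The divisor $D$ is reduced, and it is the pullback of the theta divisor $\Theta_w$ of a principal polarization on $A_w$.
\end{lemma}
\begin{proof}
No component of $D$ lies in $D_0\cup D_\infty$. On $U=P\setminus(D_0\cup D_\infty)$, the form
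\begin{equation}\label{eq:dlog}
d\log F=\sum_j\psi_j\eta_j
\end{equation}
has only finitely many zeros. Hence $D$ is reduced.

Each $\alpha_j\alpha_k$ fixes $F$, and $\beta_1\cdots\beta_g$ takes $F$ to $1/F$. So $D$ is invariant under $K$, and descends along the \'etale map $P\to A_w$ to a divisor $\Theta_w$. Now $D$ is linearly equivalent to $D_\infty$, which is a sum of pullbacks of divisors of degree two, one from each factor. Thus $D$ is ample and $D^g=2^g g!$. It follows that $\Theta_w$ is ample with $\Theta_w^g=g!$.
\end{proof}

\subsection{The polar curve}

\begin{proposition}\label{prop:count}
We have $\gd D=2^g\,(M_g-N(w))$.
\end{proposition}
\begin{proof}
Take $\omega=\sum\omega_j\eta_j$ general. By Lemma \ref{lem:general}, $Z_D(\omega)$ is reduced and lies in $U$. By \eqref{eq:dlog}, it is isomorphic to the scheme
\begin{equation}\label{eq:system}
\{(z,\lambda)\in P\times\C^*\,:\,\psi_j(z_j)=\lambda\omega_j\text{ for all }j,\ \ F(z)=1\}.
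\end{equation}
Here the first $g$ equations force $z\in U$ and $dF(z)\ne0$.

Let $\Gamma$ be the fibre product over the $\lambda$-line $\PP^1$ of the $g$ maps $\psi_j/\omega_j:E_{w_j}\to\PP^1$. Each of these is \'etale over $0$ and $\infty$, and their branch loci are pairwise disjoint because $\omega$ is general. So $\Gamma$ is a smooth projective curve, possibly disconnected. It is finite and flat over $\PP^1$, and \'etale over $0$ and $\infty$. The function $F$ is regular and nonzero on $\Gamma$ away from $\lambda=\infty$. We must count the zeros of $F-1$ on $\Gamma$ which do not lie over $0$ or $\infty$.

\vspace{2mm}\noindent{\bf The fibre over $\infty$.}
At a point of this fibre each $u_j$ is $0$ or $\infty$. Let $I$ be the set of $j$ with $u_j=0$. Each subset $I\subset\{1,\ldots,g\}$ arises from exactly $2^g$ points. Near such a point $u_j\sim\pm(\lambda\omega_j)^{-1}$ for $j\in I$, and $u_j\sim\pm\lambda\omega_j$ for $j\notin I$. Hence
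\[F\sim\pm\,\lambda^{g-2|I|}\prod_{j\notin I}\omega_j\prod_{j\in I}\omega_j^{-1}.\]
For general $\omega$, this shows that $F-1$ has no zero in the fibre, even when $|I|=g/2$. It also shows that the number of poles of $F$ on $\Gamma$ is
\[
2^g\sum_{k<g/2}(g-2k)\binom gk
=2^g g\sum_{k<g/2}\left(\binom{g-1}{k}-\binom{g-1}{k-1}\right)=2^gM_g .
\]

\vspace{2mm}\noindent{\bf The fibre over $0$.}
At a point $z$ of this fibre each $z_j$ is a simple zero of $\psi_j$, so $c_j=(d\psi_j/\eta_j)(z_j)$ is nonzero. On $\Gamma$ we have $d\psi_j=\omega_j\,d\lambda$, and \eqref{eq:dlog} becomes
\[d\log F=\lambda\sum_j\omega_j\eta_j=\lambda\Big(\sum_j\frac{\omega_j^2}{c_j}+O(\lambda)\Big)d\lambda .\]
The finitely many tuples $(c_j)$ do not depend on $\omega$, so for general $\omega$ every sum $\sum\omega_j^2/c_j$ is nonzero. Every component of $\Gamma$ meets this fibre, so $F$ is nonconstant on every component. Moreover, every zero of $F-1$ in this fibre has order exactly two.

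The points of the fibre correspond bijectively to the tuples $u_j=\pm s_j^{\epsilon_j}$, where $s_j^2=w_j$ and $\epsilon\in\{\pm1\}^g$. Fix $\epsilon$. If $\prod w_j^{\epsilon_j}=1$, then $F=1$ for exactly half of the $2^g$ choices of signs. Otherwise $F=1$ for none of them. So $F-1$ has $2^{g-1}N(w)$ double zeros over $0$.

\vspace{2mm}
The function $F-1$ has as many zeros as poles on $\Gamma$. The scheme \eqref{eq:system} therefore has length $2^gM_g-2\cdot2^{g-1}N(w)$.
\end{proof}

\subsection{Values of $N(w)$}

\begin{lemma}\label{lem:half}
We always have $N(w)\le2^{g-1}$. Equality holds if $g$ is even and every $w_j=\sqrt{-1}$.
\end{lemma}
\begin{proof}
Changing $\epsilon_1$ multiplies $\prod w_j^{\epsilon_j}$ by $w_1^{\pm2}\neq1$. This gives the inequality. In the special case the product is always $\pm1$, and changing $\epsilon_1$ changes its sign.
\end{proof}

\begin{lemma}\label{lem:subset}
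Let $g,b,c$ be as in Corollary \ref{cor:values}(2). For each integer $0\le k<c^b$ there is a $w$ with $N(w)=2k$.
\end{lemma}
\begin{proof}
We first build a list of $g-1$ positive integers and a target $L$ such that exactly $k$ sublists have sum $L$. Sublists are distinguished by their sets of indices.

Put $n=2^{b+1}$. Start with two copies of each of $1,2,\ldots,2^{b-1}$, and $b$ copies of each of $n,n^2,\ldots,n^{b-1}$. Let $S$ be the total of this initial list. A sum of a sublist has the form $a+\sum_{i=1}^{b-1} a_in^i$, with $0\le a\le n-2$ and $0\le a_i\le b<n$. So the sum determines $a$ and the $a_i$. A value $a<2^b$ is obtained in $a+1$ ways, as these correspond to ordered pairs of nonnegative integers with sum $a$. A value $a_i$ is obtained in $\binom b{a_i}$ ways.

Write $k=\sum_{i=0}^{b-1}k_ic^i$ with $0\le k_i<c$. For each $i$ with $k_i>0$ put
\[T_i=k_i-1+\lfloor b/2\rfloor\,(n+n^2+\cdots+n^i).\]
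Since $c\le2^b$, exactly $k_ic^i$ sublists of the initial list have sum $T_i$. In particular $T_i\le S$.

Let $L=2S+1$, and append the numbers $L-T_i$ to the list. Each is at least $S+1$, so a sublist with sum $L$ contains exactly one of them. The number of such sublists is therefore $\sum k_ic^i=k$. The list now has at most $b^2+2b\le g-2$ entries. Fill it up to length $g-1$ with copies of $2L+1$. This does not change the count. Call the resulting list $t_1,\ldots,t_{g-1}$.

Finally put $t_g=\sum_{j<g}t_j-2L>0$ and $w_j=2^{t_j}$. Then $N(w)$ counts the solutions of $\sum\epsilon_jt_j=0$. When $\epsilon_g=-1$, this equation says that the $t_j$ with $j<g$ and $\epsilon_j=-1$ have sum $L$. So there are $k$ solutions with $\epsilon_g=-1$, and by symmetry $k$ with $\epsilon_g=1$.
\end{proof}

\section{Degrees}\label{sec:deg}

It remains to assemble the proofs. We use the standard fact that the Gauss map of a theta divisor is dominant if and only if the polarization is indecomposable \cite[Section 4.4]{BL}. Translation does not change the Gauss degree, so we may take theta divisors to be symmetric.

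\begin{proof}[Proof of Theorem \ref{thm:subvariety}]
Since $A$ is simple, $V_0=\{0\}$. Since $d<g$, some nonzero $\omega\in V$ vanishes on $T_xX$. Apply Proposition \ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quadric}]
Let $Q\ne0$ be a quadratic form vanishing on $V_0$. By Proposition \ref{prop:gradients}, there is a point $x\in A[2]\cap\Theta^{\sm}$ and a form $\omega$ conormal to $\Theta$ at $x$ with $Q(\omega)\ne0$. Then $\omega\notin V_0$. As $2x=0$ and $\Theta=-\Theta$, the point $x$ is a smooth centre of $\Theta$. Proposition \ref{prop:main} gives $\gd\Theta\ge2^{g-1}$.

We now find $Q$ in the three cases. The existence of $Q$ is invariant under isogeny, so in (2) and (3) we may assume that $A$ is the product.

In case (1), $V_0=\{0\}$ and any nonzero $Q$ will do.

In case (2), write $A=A_1\times A_2$. Every nonzero abelian subvariety contains $A_1$ or $A_2$. Choose nonzero $v_i\in T_0A_i$ and take $Q(\omega)=\omega(v_1)\omega(v_2)$.

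In case (3), every nonzero abelian subvariety contains the image of a map $z\mapsto(mz,nz)$ from $B$, with $(m,n)\in\Z^2\setminus\{0\}$. So if $\omega=(\omega_1,\omega_2)$ lies in $V_0$, the forms $\omega_1,\omega_2$ on $B$ are linearly dependent. Choose independent $v,v'\in T_0B$ and take $Q(\omega)=\omega_1(v)\omega_2(v')-\omega_1(v')\omega_2(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
A simple $(A,\Theta)$ is indecomposable, so the inequality is case (1) of Theorem \ref{thm:quadric}.

Let $C$ be hyperelliptic of genus $g$, with involution $\iota$. The theta divisor of $J(C)$ is birational to the symmetric product $C^{(g-1)}$. Its Gauss map sends a general divisor $E$ to the canonical divisor $E+\iota E$. A general canonical divisor consists of $g-1$ distinct conjugate pairs, so it has $2^{g-1}$ preimages \cite{An}. Finally, let $C$ be $y^2=f(x)$, where $f$ has degree $2g+2$ and algebraically independent coefficients. Then $f$ has Galois group $S_{2g+2}$ over the field of its coefficients, and Zarhin's theorem \cite{Za} gives $\operatorname{End}J(C)=\Z$. So $J(C)$ is simple.
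\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
By Lemma \ref{lem:principal}, Proposition \ref{prop:count} and \eqref{eq:isogeny}, we have $\gd\Theta_w=M_g-N(w)$. The $g$ binomial coefficients $\binom{g-1}{k}$ have sum $2^{g-1}$. For $g\ge3$ they are not all equal, so $M_g>2^{g-1}$. By Lemma \ref{lem:half} the Gauss degree is positive, and hence $(A_w,\Theta_w)$ is indecomposable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:values}]
For (1), take $g=6$ and every $w_j=\sqrt{-1}$. By Lemma \ref{lem:half} the degree is $60-32=28$.

For (2), combine Theorem \ref{thm:family} with Lemma \ref{lem:subset}. These degrees are even, because the Gauss map of a symmetric divisor is invariant under $-1$. Since $c\ge2^b/(b+1)$ and $b=\sqrt g+O(1)$, we have
\[\log_2c^b\ge b^2-b\log_2(b+1)=g-O(\sqrt g\log g).\qedhere\]
\end{proof}

\begin{remark}
For $g=4$ and every $w_j=\sqrt{-1}$, the formula gives $12-8=4$. By \cite[Proposition 4.2]{CGS}, this member of the family is Varley's fourfold. The abelian varieties with $g$ even and every $w_j=\sqrt{-1}$ belong to the class attached to Gaussian lattices, whose vanishing theta constants were studied by Beauville \cite{Be}.
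\end{remark}

\begin{remark}
Lemmas \ref{lem:conservation} and \ref{lem:local} apply to every symmetric theta divisor. If $\gd\Theta<2^{g-1}$, they show that each point of $A[2]\cap\Theta^{\sm}$ lies on a curve contracted by the Gauss map. The first examples of positive-dimensional Gauss fibres are due to Auffarth and Codogni \cite{AC}. If instead $A$ is simple and $\gd\Theta=2^{g-1}$, then each point of $A[2]\cap\Theta^{\sm}$ is the only point of $\Theta^{\sm}$ in its fibre.
\end{remark}

\appendix
\section{Gradients of odd theta functions}\label{sec:theta}

The following is the direction we need of a theorem of Dalla Piazza, Fiorentino, Grushevsky, Perna and Salvati Manni \cite[Theorem 2]{DFGPS}. We include a proof for completeness.

\begin{proposition}\label{prop:gradients}
Let $(A,\Theta)$ be indecomposable, with $\Theta$ symmetric, and let $Q$ be a nonzero quadratic form on $V$. Then there are a point $x\in A[2]\cap\Theta^{\sm}$ and a form $\omega$ conormal to $\Theta$ at $x$ such that $Q(\omega)\neq0$.
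\end{proposition}

\begin{proof}
Write $A=\C^g/(\Z^g+\tau\Z^g)$. For $\epsilon,\delta\in\{0,1\}^g$, let
\[
\theta_{\epsilon,\delta}(z)=\sum_{m\in\Z^g+\epsilon/2}\exp\big(\pi i\,m^t\tau m+2\pi i\,m^t(z+\delta/2)\big).
\]
After translating by a point of $A[2]$, we may assume that $\Theta$ is the divisor of $\theta=\theta_{0,0}$. Up to a nowhere vanishing factor, $\theta_{\epsilon,\delta}$ is the translate of $\theta$ by $x=(\tau\epsilon+\delta)/2\in A[2]$. If $\epsilon\cdot\delta$ is odd, then $\theta_{\epsilon,\delta}$ is an odd function, so $x\in\Theta$. In that case $d\theta_{\epsilon,\delta}(0)$ is either zero or spans the conormal line at the smooth point $x$. It thus suffices to show that a quadratic form $Q$ vanishing on all these gradients is zero.

For $\sigma\in(\Z/2)^g$, let
\[f_\sigma(z)=\sum_{m\in\Z^g+\sigma/2}\exp\big(2\pi i\,m^t\tau m+4\pi i\,m^tz\big).\]
These functions form a basis of the base point free system $|2\Theta|$. Multiply two theta series and sum over the half-sum and half-difference of the two indices. This gives the addition formulas
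\begin{align}
\theta_{\epsilon,\delta}(z)^2&=\sum_\sigma(-1)^{\sigma\cdot\delta}f_\sigma(z)f_{\sigma+\epsilon}(0),\label{eq:add1}\\
\theta(y+z)\,\theta(y-z)&=\sum_\sigma f_\sigma(y)f_\sigma(z).\label{eq:add2}
\end{align}

Let $\Delta=Q(\partial/\partial z_1,\ldots,\partial/\partial z_g)$, and put $a_\sigma=f_\sigma(0)$ and $b_\sigma=\Delta f_\sigma(0)$. Apply $\Delta$ to \eqref{eq:add1} at $z=0$. For $\epsilon\cdot\delta$ odd we get
\[\sum_\sigma(-1)^{\sigma\cdot\delta}\,b_\sigma a_{\sigma+\epsilon}=2\,Q\big(d\theta_{\epsilon,\delta}(0)\big)=0.\]
By Fourier inversion on $(\Z/2)^g$, the function $\sigma\mapsto b_\sigma a_{\sigma+\epsilon}$ is invariant under $\sigma\mapsto\sigma+\epsilon$. That is, $b_\sigma a_{\sigma+\epsilon}=b_{\sigma+\epsilon}a_\sigma$ for all $\sigma$ and $\epsilon$. The vector $(a_\sigma)$ is nonzero, so $b_\sigma=\kappa a_\sigma$ for some constant $\kappa$.

Now apply $\Delta$ to \eqref{eq:add2} in the variable $z$, at $z=0$:
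\[2\,\theta(y)\,\Delta\theta(y)-2\,Q\big(d\theta(y)\big)=\kappa\sum_\sigma f_\sigma(y)a_\sigma=\kappa\,\theta(y)^2.\]
Hence $Q(d\theta(y))=0$ for every $y\in\Theta$. The Gauss map of $\Theta$ is dominant, so $Q=0$.
\end{proof}

\begin{thebibliography}{DFGPS}

\bibitem[AMSV]{AMSV} M. Adams, C. McCrory, T. Shifrin, R. Varley, \emph{Symmetric Lagrangian singularities and Gauss maps of theta divisors}, in Singularity theory and its applications I, Lecture Notes in Math. 1462, Springer, 1991.

\bibitem[AP]{AP} A. Alzati, G. P. Pirola, \emph{On the holomorphic length of a complex projective variety}, Arch. Math. 59 (1992), 398--402.

\bibitem[An]{An} A. Andreotti, \emph{On a theorem of Torelli}, Amer. J. Math. 80 (1958), 801--828.

\bibitem[AC]{AC} R. Auffarth, G. Codogni, \emph{Theta divisors whose Gauss map has a fiber of positive dimension}, arXiv:1912.10518; J. Algebra 548 (2020), 153--161.

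\bibitem[Be]{Be} A. Beauville, \emph{Abelian varieties associated to Gaussian lattices}, in A celebration of algebraic geometry, Clay Math. Proc. 18, Amer. Math. Soc., 2013.

\bibitem[BL]{BL} C. Birkenhake, H. Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem[CvdG]{CvdG} C. Ciliberto, G. van der Geer, \emph{Andreotti--Mayer loci and the Schottky problem}, Doc. Math. 13 (2008), 453--504.

\bibitem[CGS]{CGS} G. Codogni, S. Grushevsky, E. Sernesi, \emph{The degree of the Gauss map of the theta divisor}, Algebra Number Theory 11 (2017), 983--1001.

\bibitem[CK]{CK} G. Codogni, T. Kr\"amer, \emph{Semicontinuity of Gauss maps and the Schottky problem}, Math. Ann. 382 (2022), 607--630.

\bibitem[DFGPS]{DFGPS} F. Dalla Piazza, A. Fiorentino, S. Grushevsky, S. Perna, R. Salvati Manni, \emph{Vector-valued modular forms and the Gauss map}, Doc. Math. 22 (2017), 1063--1080.

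\bibitem[De]{De} O. Debarre, \emph{Sur les vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier en codimension 3}, Duke Math. J. 57 (1988), 221--273.

\bibitem[JKLM]{JKLM} A. Javanpeykar, T. Kr\"amer, C. Lehn, M. Maculan, \emph{The monodromy of families of subvarieties on abelian varieties}, arXiv:2210.05166.

\bibitem[Po]{Po} C. Podelski, \emph{The Gauss map on theta divisors with transversal $A_1$ singularities}, J. Singul. 27 (2024), 128--148.

\bibitem[Va]{Va} R. Varley, \emph{Weddle's surfaces, Humbert's curves, and a certain 4-dimensional abelian variety}, Amer. J. Math. 108 (1986), 931--951.

\bibitem[Ve]{Ve} A. Verra, \emph{The degree of the Gauss map for a general Prym theta-divisor}, J. Algebraic Geom. 10 (2001), 219--246.

\bibitem[Za]{Za} Yu. G. Zarhin, \emph{Hyperelliptic Jacobians without complex multiplication}, Math. Res. Lett. 7 (2000), 123--132.

\end{thebibliography}
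\end{document}
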